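\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\sB}{\mathsf B}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sk}{\mathsf k}
\newcommand{\sx}{\mathsf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\dd}{\mathrm d}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\title[Random waves for almost every metric]{Berry's random wave conjecture for almost every metric on a high-dimensional manifold}
\author{Claude}
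\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the Laplacian of a Gaussian random metric $e^{2f}g_0$ of finite smoothness on an arbitrary closed connected manifold whose dimension is large compared with the smoothness. Almost surely, the whole sequence of eigenfunctions converges locally, in law and in all moments, to Berry's isotropic Gaussian wave. The metric does not depend on the frequency, no eigenfunction is discarded, and nothing is assumed about the geodesic flow. We also obtain the predicted bound $O(\sqrt{\log\lambda})$ for the sup norms and the Nazarov--Sodin asymptotics for the number of nodal domains. The proof realizes a small-scale part of the metric as a Brownian motion and follows the resolvent, damped by the It\^o corrector of this noise, until only $O(\log\lambda)$ levels remain in the spectral window.
\end{abstract}
\maketitle
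\tableofcontents

\section{Introduction}

This paper concerns the shape of individual high-frequency Laplace eigenfunctions on a fixed closed manifold. Berry \cite{Berry} predicted that in a chaotic system an eigenfunction, seen at the scale of its wavelength, looks like a random superposition of plane waves. The limit object is the centred Gaussian field $\sB$ on $\R^n$ with
\[
\E\,\sB(y)\sB(y')=\int_{S^{n-1}}e^{i\omega\cdot(y-y')}\,\dd\omega ,
\]
where $\dd\omega$ is the uniform probability measure. The conjecture was made precise for value distributions in \cite{HR} and for local limits in \cite{ABL,Ing}.

The same model predicts sup norms of order $\sqrt{\log\lambda}$, and a number of nodal domains proportional to $\lambda^n$ \cite{BS,NS}. The predictions for sup norms and high moments fail on some arithmetic hyperbolic manifolds \cite{RS}. It is therefore natural to ask whether they hold for a typical metric.

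\subsection{The random metric}
Let $(M,g_0)$ be smooth, closed and connected, of dimension $n$, with Laplacian $\Delta$. Fix $\alpha$, put $\sigma=\alpha+n/2$, and let $f$ be the centred Gaussian field with covariance $\mathsf C=(1-\Delta)^{-\sigma}$. For every $r<\alpha$, the field is almost surely $C^r$ and its law charges every $C^r$ neighbourhood of $0$. We study $g=e^{2f}g_0$. Let $(\varphi_j)$ be any real orthogonal eigenbasis,
\[
-\Delta_g\varphi_j=\lambda_j^2\varphi_j,\qquad \int_M\varphi_j^2\,\dd v_g=\vol_g(M).
\]
Throughout the paper we assume
\begin{equation}\label{hyp}
\alpha\ge1000,\qquad n\ge C_0\alpha^2,
\end{equation}
where $C_0$ is a large absolute constant.

\subsection{The main result}
We prove that, almost surely, $\varphi_j$ rescaled around a random point converges to $\sB$ along the full sequence. Moreover
\[
\|\varphi_j\|_\infty=O\big(\sqrt{\log\lambda_j}\big),\qquad
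\#\{\text{nodal domains of }\varphi_j\}\sim c_{\rm NS}\vol_g(M)\lambda_j^n .
\]
The precise statements are in Section \ref{s:main}. In particular, for every $r$ and every sufficiently large $n$, metrics with these properties are $C^r$-dense in each smooth conformal class. The result does not cover low dimensions, $C^\infty$ metrics, or any metric prescribed in advance.

\subsection{Random waves and resolvent flows}
Gaussian limits are known for specially chosen toral eigenfunctions \cite{Bourgain,Ing}, for propagated Lagrangian states \cite{IR,IV1}, and in a weak form on random regular graphs \cite{BSz}. To our knowledge, no closed manifold of dimension at least two was known on which Berry's conjecture holds for every eigenbasis.

The general sup-norm bound $O(\lambda^{(n-1)/2})$ is improved by a logarithmic factor in negative curvature \cite{Berard}, by a power in arithmetic cases \cite{IS}, and to $o(\lambda^{(n-1)/2})$ for generic metrics \cite{SZ}. Logarithmic gains in the Weyl law for typical metrics are proved in \cite{CG}. A power gain for sup norms is obtained in \cite{IV2}, after a random pseudodifferential perturbation that depends on the frequency. Whether a generic metric has even one sequence of eigenfunctions with unbounded nodal count is listed as open in \cite{Zel}.

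Our method builds on random matrix theory. Coupling a Brownian perturbation with a decreasing imaginary part is the method of \cite{vSW,DY}. The closest work is that of Yang and Yin \cite{YY}, which builds on \cite{BDH,OAI}. They prove delocalization, quantum unique ergodicity and GOE statistics for weakly disordered Anderson models on discrete tori. Scalar versions of our observables $q,\cT,\cK$ appear there. Section \ref{s:wick} is related to the eigenvector moment flow \cite{BY}. Section \ref{s:init} uses a complex shift of the couplings, as in the Lloyd model \cite{Lloyd}, and a resampling argument in the spirit of \cite{Chat}.

Three additional difficulties arise here. The initial resolvent is not explicit, and it involves an unknown geodesic flow over polynomially long times. A metric perturbation couples to the gradient of a wave as well as to its value. Finally, we need Gaussian statistics in space for each single eigenfunction.

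\subsection{Physical considerations}
The part of $f$ at the wavelength $\lambda^{-1}$ has amplitude $\lambda^{-\alpha}$. By the golden rule it mixes the levels in a relative window $\lambda^{-2\alpha}$, which contains about $\lambda^{n-2\alpha}$ levels. For $n>2\alpha$, a wave is thus scattered many times before individual levels are resolved. This heuristic explains why no dynamical hypothesis appears. The stronger condition \eqref{hyp} comes from Section \ref{s:init}, and we do not claim that it is optimal.

\subsubsection*{Structure of the paper}
Section \ref{s:not} constructs the resolvent flow, and Section \ref{s:main} states the results. Section \ref{s:init} estimates the initial resolvent, Section \ref{s:flow} propagates the estimate, and Section \ref{s:wick} proves Wick's rule for the columns of the resolvent. Section \ref{s:end} reaches the logarithmic scale and returns to eigenfunctions.

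\section{Notation, definitions and problem formulation}\label{s:not}

Fix $N\ge1$ and an integer $m\ge100$, and put $\eps=1/m$. We work on the event $\|f\|_{C^4}\le N$ and treat moments of order at most $m$. We also fix $r_0$ small in terms of $N$, and then a sufficiently small $\rho$. Implicit constants may depend on these data, but not on the semiclassical parameter $h$. Put
\[
\ell=\log(1/h),\quad \vt=h^{1/(20\alpha)},\quad L=\vt^3/h,\quad
\mathfrak b=h^{\eps/(5n)},\quad s_0=h^{2\alpha+1},\quad \eta_0=h^{3\alpha/2}.
\]
We write ``w.o.p.'' for ``outside an event of probability $O(h^\infty)$''. Frequencies and $C^4$ norms of conformal factors refer to $g_0$. Unless stated otherwise, all other lengths, derivatives and norms refer to $h^{-2}g_0$. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, $T^T$ is the transpose of $T$, and $\Im T=(T-T^*)/2i$.

With $\kappa=(n-2)/2$ and derivatives taken in $g_0$, set
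\[
P(f)=-h^2\Delta+W(f),\qquad W(f)=h^2(\kappa\Delta f+\kappa^2|\nabla f|^2)-e^{2f}.
\]
Then $\psi=e^{\kappa f}\varphi_j$ solves
\begin{equation}\label{eig}
P(f)\psi=(h^2\lambda_j^2-1)e^{2f}\psi .
\end{equation}

\subsection{Decomposition of the field}
We use two families of bumps. Let $\{p_j\}$ be a maximal $\vt^5$-separated set for $g_0$. Its Voronoi cells $Q_j$ have rescaled radius at most $\vt^2L$. Fix an embedding $\iota$ of $M$ in Euclidean space. Let $\chi_j$ be the projection on frequencies $\le h^{-1/2}$ of
\[
h^{1/2}\big(1+\vt^{-10}|\iota-\iota(p_j)|^2\big)^{-n}.
\]
The projection changes this function by $O(h^\infty)$. Hence $\chi_j>0$, $|\nabla^k\chi_j|\lesssim(\vt^2L)^{-k}\chi_j$ and $\sum_j\chi_j\lesssim h^{1/2}$. Also $\chi_j\gtrsim h^{1/2}$ within distance $10\vt^2L$ of $p_j$.

Next take a maximal $\rho$-separated set in the rescaled metric. We call its points $a,b,u,v,\dots$ \emph{sites}. Their number is $\Lambda\asymp h^{-n}$. Let $\xi\in C_c^\infty(B(0,1))$ be real, with integral one and vanishing moments of orders $1,\dots,1500nm$. In normal coordinates $y$ at $a$, define a function $\xi_a$ and a map $E_a:\mathbb C^{n+1}\to L^2$ by
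\[
\langle\xi_a,\psi\rangle=\int\mathfrak b^{-n}\xi(y/\mathfrak b)\,\psi\,\dd y,\qquad
E_a^T\psi=\int\mathfrak b^{-n}\xi(y/\mathfrak b)\,(\psi,\nabla\psi)\,\dd y .
\]
Different sites have disjoint supports.

Let $\mathsf C'=\min(\mathsf C,(h/\vt^2)^{2\sigma})$. Estimating integer Sobolev norms and interpolating, we get in $L^2(g_0)$
\[
\Big\|\mathsf C^{-1/2}\sum c_j\chi_j\Big\|\lesssim h^{1/4}|c|,\qquad
\Big\|\mathsf C'^{-1/2}\sum c_a\xi_a\Big\|\lesssim h^{-\alpha}\mathfrak b^{-\alpha-n}|c|\le h^{-\alpha-\eps}|c| .
\]
Thus $\sum\chi_j\otimes\chi_j\le\mathsf C-\mathsf C'$ and $s_0\sum\xi_a\otimes\xi_a\le\mathsf C'$. Put $\eta=A\ell/\Lambda$, where the large constant $A$ is chosen in Section \ref{s:end}. We can realize $f$ as a sum of independent Gaussian terms,
\[
f=f_\flat+\sum_j\theta_j\chi_j+f_\sharp+\sum_a\beta_a(s_0-\eta)\,\xi_a .
\]
Here $f_\flat$ has frequencies $\le\vt^2/h$, the covariance of $f_\sharp$ is at most $\mathsf C'$, the $\theta_j$ are standard normal, and the $\beta_a$ are Brownian motions. We condition each $\theta_j$ to lie in $[-\ell,\ell]$, which changes probabilities by $O(h^\infty)$.

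Let $f_>$ be the part of $f_\sharp$ with frequencies above $\vt/h$. The $k$-th derivatives of $f_\sharp$ and $f_>$ in $g_0$ have pointwise variance $O((h/\vt^2)^{2\alpha-2k})$ for $k\le5$. So on $\{\|f\|_{C^4}\le N\}$, w.o.p.,
\begin{equation}\label{good}
\|f_\flat\|_{C^4}\le N+1,\qquad \|f_\sharp\|_{C^4}+\|f_>\|_{C^4}\le h^{\alpha-5}.
\end{equation}
All estimates below are made on the event \eqref{good}. We stop the Brownian motions if some $|\beta_a|$ reaches $h^\alpha$, which w.o.p.\ does not happen. Set
\[
f_\circ=f_\flat+\sum\theta_j\chi_j,\qquad f_0=f_\circ+f_\sharp,\qquad P_\circ=P(f_\circ),\qquad \sk_a=e^{f_\flat(a)},
\]
and let $\mathcal F_0$ be generated by $f_\flat,\theta,f_\sharp$. Let $W_a',W_a''$ be the derivatives of $W(f_0+\beta\xi_a)$ at $\beta=0$. Their sup norms, and the norm of $E=(E_a)_a$, are $O(h^{-\eps})$. Evaluating the derivatives at $|\beta|\le h^\alpha$ changes them by $O(h^{\alpha-1})$.

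\subsection{Small bumps as scatterers of finite rank}
Let $C_a$ be the ball of radius $r_0$ about $a$, let $\|\cdot\|_{C_a}$ be its $L^2$ norm, and put
\[
|\psi|_a=\|\psi\|_{C_a}+h^{-200}\|P_\circ\psi\|_{C_a}.
\]

\begin{lemma}\label{l:loc}
\textup{(i)} We have $|E_a^T\psi|\lesssim|\psi|_a$. There are real symmetric matrices
$B_a=\operatorname{diag}(-n\sk_a^2,n-2,\dots,n-2)+o(1)$ such that
\[
\langle\psi,W_a'\psi'\rangle=(E_a^T\psi)^TB_aE_a^T\psi'+O(h^{199}|\psi|_a|\psi'|_a).
\]
\textup{(ii)} If $T=T^T$ and $|Tw|_a\lesssim h^{-5}\|w\|$ for all $w$ supported in $C_a$, then
\[
\langle W_a'\psi,TW_a'\psi'\rangle=(B_aE_a^T\psi)^T(E_a^TTE_a)(B_aE_a^T\psi')+O(h^{190}|\psi|_a|\psi'|_a).
\]
\textup{(iii)} Let $\cA$ satisfy $\|(\cA-P_\circ)\psi\|_{C_a}\le h^{300}\|\psi\|_{2C_a}$ for all $a,\psi$. For $2\le p\le\infty$ and scalar or Hilbert-valued $\psi$,
\[
\big\|(\|\psi\|_{C_a})_a\big\|_{p}\lesssim\big\|(E_a^T\psi)_a\big\|_{p}+h^{-1}\big\|(\|\cA\psi\|_{C_a})_a\big\|_{p}.
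\]
The same holds with $|\psi|_a$ on the left and $h^{-200}$ in place of $h^{-1}$.
\end{lemma}

\begin{proof}
For small $r_0$ the Dirichlet problem for $P_\circ$ on $C_a$ is coercive. So $\psi$ differs in $L^2(C_a)$ by $O(\|P_\circ\psi\|_{C_a})$ from a solution $\psi^\natural$ of $P_\circ\psi^\natural=0$. By Bernstein's inequality, all derivatives of the coefficients of $P_\circ$ are bounded. Hence those of $\psi^\natural$ on $\frac12C_a$ are $O(\|\psi^\natural\|_{C_a})$. By the vanishing moments, $E_a^T\psi^\natural$ is the $1$-jet of $\psi^\natural$ at $a$, up to $O(h^{300}\|\psi^\natural\|_{C_a})$.

For two solutions, integration by parts and the equation turn $\langle\psi^\natural,(\dd W(f_\circ)\xi_a)\psi'^\natural\rangle$ into $\langle\xi_a,\mathfrak q\rangle$. Here $\mathfrak q$ is a symmetric bilinear form in the $1$-jets, with smooth coefficients. Up to coefficients $O(h)$ it equals $(n-2)\nabla\psi^\natural\cdot\nabla\psi'^\natural-ne^{2f_\circ}\psi^\natural\psi'^\natural$. Let $B_a$ be its matrix at $a$. This gives (i), and two applications of (i) give (ii).

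For (iii), the same decomposition gives, with $C$ independent of $\rho$,
\[
\|\psi\|^2_{B(a,\rho)}\le C\rho^n\big(|E_a^T\psi|^2+\rho^2\|\psi\|_{C_a}^2\big)+Ch^{-2}\|P_\circ\psi\|^2_{C_a}.
\]
Each $C_b$ is covered by at most $C\rho^{-n}$ of these balls. Take norms over $b$. The term with $\rho^2$ is absorbed for small $\rho$, and the term with $\cA-P_\circ$ for small $h$.
\end{proof}

\subsection{Outgoing resolvents and the corrector}
In normal coordinates at $a$, conjugate $P(f')$ by the half-density so that it acts on $L^2(\dd y)$. Let $\tilde\zeta$ be a smooth function of $y/L$ with values in $[0,1]$, equal to $1$ for $|y|\le3L$ and supported in $|y|\le4L$. Use it to interpolate the divergence-form coefficients with those of $-\Delta_y-\sk_a^2$. This gives an operator $P_a[f']$ on $\R^n$. Put
\[
R_a[f']=(P_a[f']-i\eta_0)^{-1},\qquad R_a=R_a[f_0].
\]

We use the following form of the limiting absorption principle \cite{PSS,JMP}. Let $\mathsf P=-\partial_i\mathsf a^{ij}\partial_j+\mathsf v-\sk^2$ be real and symmetric, with $\sk$ in a compact subset of $(0,\infty)$. Suppose that
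\[
|\partial^k(\mathsf a-I)|+|\partial^k\mathsf v|\le c\langle y\rangle^{-|k|}\qquad(|k|\le2),
\]
with $c$ small. Then for $1/2<\gamma\le1$, the operator $\langle y\rangle^{-\gamma}(\mathsf P-z)^{-1}\langle y\rangle^{-\gamma}$ is uniformly bounded and uniformly H\"older continuous for $|\operatorname{Re}z|\le c$, $0<\Im z\le1$. The constants depend only on the strict Mourre estimate for the generator of dilations and on the first two commutators, all of which are uniform here.

\begin{lemma}\label{l:out}
Let $f'$ be $f_\circ$, $f_0$ or $f_0-f_>$, and let $\mathcal B=B(0,20L)$. Then
$\|R_a[f']\|_{L^2(\mathcal B)\to H^2(\mathcal B)}\lesssim L/\vt\le h^{-1}$.
Between two unit balls in $\mathcal B$ the norm is $O(\ell)$, and it is $O(1)$ if their distance is bounded. For sites $b$ at bounded distance from $a$, the matrix $E_b^T(\Im R_a)E_a$ is, up to $o(1)$, the matrix of $1$-jets at $(y,y')=(b,a)$ of
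\[
\gamma_n\sk_a^{n-2}\int_{S^{n-1}}e^{i\sk_a\omega\cdot(y-y')}\dd\omega ,\qquad\gamma_n>0 .
\]
\end{lemma}

\begin{proof}
The coefficient condition holds with $c=O(\vt^3)$, and with any point of $\mathcal B$ as origin. Taking $\gamma$ close to $1/2$ and using ellipticity gives the first bound. The spectral density near $0$, compressed to any unit ball, is bounded. By Cauchy--Schwarz it is bounded between any two unit balls, and integration against $|z-i\eta_0|^{-1}$ gives $O(\ell)$.

By equicontinuity in $z$, the operator $R_a$ is locally within $o(1)$ of the flat outgoing resolvent, whose imaginary part has the stated kernel. The mean value formula for the Helmholtz equation gives maps $\tilde E_b$, bounded in $L^2$, with $E_b^T\psi=\tilde E_b^T\psi+O(h^{1/3}|\psi|_b)$. Since $P_a[f_0]\Im R_a=\eta_0\operatorname{Re}R_a$, we may replace $E$ by $\tilde E$ on both sides of $\Im R_a$.
\end{proof}

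Thus $J_a=E_a^T(\Im R_a)E_a=\gamma_n\sk_a^{n-2}\operatorname{diag}(1,\sk_a^2/n,\dots,\sk_a^2/n)+o(1)$. Except in Section \ref{s:init}, we replace $E_a$ by $E_aJ_a^{-1/2}$ and $B_a$ by $J_a^{1/2}B_aJ_a^{1/2}$, so that $J_a=1$. The block-diagonal matrix $B=(B_a)$ and its inverse are bounded.

Define the corrector and the damping by
\[
\cZ=\sum_a\big(W_a'R_aW_a'-\tfrac12W_a''\big),\qquad
Z=(s-\eta)\cZ+i\eta EB^2E^T+ih^{3n}.
\]
As $s$ decreases from $s_0$ to $\eta$, we follow
\[
G=\Big(P\big(f_0+\textstyle\sum_a\beta_a(s_0-s)\xi_a\big)-Z\Big)^{-1},\qquad \Gamma=E^TGE .
\]
The inverse exists because $\Im Z\ge h^{3n}$. The matrix $\Gamma$ is symmetric, with blocks $\Gamma_{ab}$ of size $n+1$. We use the time $\tau=\log(s_0/s)$ and put $K=\Lambda s$.

\begin{lemma}\label{l:ward}
We have $\|G\|+\|\Gamma\|\lesssim1/s$, $\ s\|GE_a\|^2\lesssim1+|\Gamma_{aa}|$, and, as quadratic forms,
\[
\pm(\Im\Gamma-s\Gamma^*B^2\Gamma)\lesssim h^{100}(s\Gamma^*\Gamma+1).
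\]
\end{lemma}

\begin{proof}
Let $\psi=Gw$. Lemma \ref{l:loc}(ii) with $T=\Im R_a$ gives
\[
\Im\langle\bar w,Gw\rangle=\langle\bar\psi,(\Im Z)\psi\rangle=s\|BE^T\psi\|^2+O\Big(h^{190}s\sum|\psi|_a^2\Big).
\]
By Lemma \ref{l:loc}(iii), $\|\psi\|^2\lesssim\sum|\psi|_a^2\lesssim\|E^T\psi\|^2+h^{-400}\|w\|^2$. All the claims follow, since $s\le h^{2000}$.
\end{proof}

\subsection{The observables}
Let $V_a$ be the block column with entries $V_{ua}=\sqrt sB_u\Gamma_{ua}$. Let $\mathfrak h$ be the space of block-diagonal matrices $X=(X_u)$, with
\[
\|X\|^2=\sum_u\big(\|X_uB_u\|_{HS}^2+\|B_uX_u\|_{HS}^2\big).
\]
We write $\|X\|_1$ and $\|X\|_\infty$ for the sum and the maximum of the operator norms $|X_u|$. Let $\Pi$ be the orthogonal projection on the identity $\one\in\mathfrak h$. Set
\begin{gather*}
(\cT X)_a=V_a^*XV_a,\qquad(\cK X)_a=V_a^TXV_a,\qquad D_a=\Gamma_{aa}(\tau)-\Gamma_{aa}(0),\\
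d=h^{100}+\max_{a,b}|\Gamma_{ab}(\tau)-\Gamma_{ab}(0)|,\qquad
q^2=\max_as\sum_b|\Gamma_{ab}|^4,\qquad \nu=\|\cT(1-\Pi)\|+\|\cK\| .
\end{gather*}

An \emph{index} $i$ is a site together with one of its $n+1$ components. Let $\Psi_i=\sqrt s\,\Gamma_{\cdot i}$, and let $\Psi_a$ be the block of these columns at the site $a$. We write $\Psi^\pm$ for $\Psi$ or $\bar\Psi$. Put $\Lambda'=\tr B^2\asymp\Lambda$, $\sQ(\sx,\sx')=\sx^TB^2\sx'$ and $c_{ii'}=\Im\Gamma_{ii'}(0)$.

Let $1\le k\le m$. An $\mathcal F_0$-measurable signed measure $\mu$ on $k$-tuples of indices is \emph{admissible} if every marginal of $|\mu|$ is pointwise $O(1/\Lambda)$. Its \emph{Wick form} is the homogeneous polynomial
\begin{equation}\label{wickform}
F(\sx)=\int\sum_{\mathfrak p}\prod_{\{l,l'\}\in\mathfrak p}\big(-c_{i_li_{l'}}\sQ(\sx,\sx)\big)\prod_{l\text{ unpaired}}\sqrt{\Lambda'}\,\sx_{i_l}\ \dd\mu ,
\end{equation}
where $\mathfrak p$ runs over the partial pairings of $\{1,\dots,k\}$. We also write $F$ for the associated symmetric $k$-linear form.

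\section{Main results}\label{s:main}

\subsection{Eigenfunctions}
Fix a finite cover of $M$ by open sets $U$ carrying smooth $g_0$-orthonormal frames. For $x\in U$ and $y\in\R^n$ put
\[
\varphi_{j,x}(y)=\varphi_j\big(\exp^{g_0}_x(e^{-f(x)}y/\lambda_j)\big).
\]

\begin{theorem}[Random wave limit]\label{t:berry}
Assume \eqref{hyp}. Almost surely, for every eigenbasis, every $w\in C_c(U)$, every $k$ and all $y_1,\dots,y_k\in\R^n$,
\[
\lim_{j\to\infty}\int\prod_{l=1}^k\varphi_{j,x}(y_l)\,w(x)\,\dd v_g(x)=\E\Big[\prod_{l=1}^k\sB(y_l)\Big]\int w\,\dd v_g .
\]
If $x$ is a random point with law $w\,\dd v_g$, then $\varphi_{j,x}\to\sB$ in law in $C^2_{\rm loc}(\R^n)$.
\end{theorem}

In particular, the whole sequence equidistributes on $M$, and all normalized $L^p$ norms with $p<\infty$ converge to their Gaussian values.

\begin{theorem}[Sup norms]\label{t:sup}
Assume \eqref{hyp}. Almost surely there is $C<\infty$ such that $\|\varphi_j\|_\infty\le C\sqrt{\log(2+\lambda_j)}$ for every eigenbasis and every $j$.
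\end{theorem}

\begin{corollary}[Nodal domains]\label{c:nodal}
Assume \eqref{hyp}. Let $\mathcal D$ be the nodal domain of $\sB$ containing $0$, and let $c_{\rm NS}=\E\,|\mathcal D|^{-1}\in(0,\infty)$. Almost surely, $\varphi_j$ has $(c_{\rm NS}+o(1))\vol_g(M)\lambda_j^n$ nodal domains.
\end{corollary}

\begin{proof}[Proofs]
See Section \ref{s:end}.
\end{proof}

\subsection{The resolvent flow}
Let $\zeta_a$ be a smooth function of $y/L$, equal to $1$ for $|y|\le L$ and supported in $|y|\le2L$. The \emph{direct term} is $H_{ba}=E_b^T\zeta_aR_aE_a$. By Lemma \ref{l:out},
\begin{equation}\label{direct}
|H_{ba}|\lesssim\ell h^{-2\eps},\qquad\sum_b|H_{ba}|^2\lesssim h^{-3}.
\end{equation}

\begin{theorem}[Initial estimate]\label{t:init}
At $\tau=0$, w.o.p., $\Gamma_{ba}=H_{ba}+O(h^{100})$ for all $a,b$, and $\|\cK\one\|_\infty=o(1)$.
\end{theorem}
\begin{proof} See Section \ref{s:init}. \end{proof}

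In the next two statements we condition on $\mathcal F_0$ and assume the conclusions of Theorem \ref{t:init}.

\begin{theorem}[Local law]\label{t:law}
Put $\delta=h^{30}+K^{-1/2}$. There are $A_1,A_2$, depending only on $n$, such that w.o.p.
\[
d\le\ell^{2A_1}\delta,\qquad\nu\lesssim\delta^{1/40}
\]
at all times $\tau\ge3\ell$ with $K\ge\ell^{A_2}$.
\end{theorem}
\begin{proof} See Section \ref{s:flow}. \end{proof}

\begin{theorem}[Wick's rule]\label{t:wick}
There is $A_3\ge A_2$, depending only on $n,m$, with the following property. Define $\tau_2$ by $K(\tau_2)=\ell^{A_3+8A_1}$, and put
\[
\bar d=(\ell/K)^{1/2}+(\ell^{A_3}K)^{-1/4}.
\]
Let $C_1$ be a constant with $4C_1^2<A$, and let $\mu$ be admissible. Then w.o.p., from time $\tau_2$ on and as long as $d\le C_1\bar d$,
\[
\max|F(\Psi^\pm_{i_1},\dots,\Psi^\pm_{i_k})|\le h^{\eps/400}.
\]
The maximum is over all indices and all choices of conjugations.
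\end{theorem}
\begin{proof} See Section \ref{s:wick}. \end{proof}

\section{The initial estimate (Theorem \ref{t:init})}\label{s:init}

We cut the wave leaving a site into many small pieces, one in each cell $Q_j$. We then show that the piece in $Q_j$ has almost zero mean with respect to $\theta_j$, however often the wave returns to that cell.

In this section $E_a$ is not normalized, so it is deterministic. We prove the first assertion of Theorem \ref{t:init} for both
\[
Z=s_0\cZ+ih^{3n}\qquad\text{and}\qquad Z'=Z+ihs_0ESE^T .
\]
Here $S$ is block diagonal, and $S_a>0$ is the leading term of $B_aJ_aB_a$, which depends only on $\sk_a$. The bounds on $G$ and $GE_a$ in Lemma \ref{l:ward} hold for both operators, with the same proof. The damping of the flow at $\tau=0$ differs from $Z$ by $O(h^{n-1})$, which is negligible. We fix $a$ and drop it from $R_a$ and $\zeta_a$.

\subsection{Spreading of the outgoing wave}

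\begin{lemma}\label{l:cone}
Let $\vt^2\le t\le1$, and let $f'$ be as in Lemma \ref{l:out}, with frequencies at most $t/h$. For $y_0,z\in B(0,5L)$,
\[
\|1_{B(z,2)}R[f']1_{B(y_0,tL)}\|\lesssim h^{-2}\Big(1+\frac{|z-y_0|}{tL}\Big)^{-(n-1)/2}.
\]
\end{lemma}

\begin{proof}
We may assume $|z-y_0|\ge10tL$. Apply $R[f']$ to a unit vector supported in $B(y_0,tL)$. Multiply the result by a cut-off that vanishes on $B(y_0,2tL)$ and equals $1$ outside $B(y_0,3tL)$. The product $w$ solves $(P_a[f']-i\eta_0)w=w_1$, where $w_1$ is supported in the annulus. Interior regularity gives $\|w_1\|_{H^k}\lesssim h^{-1}$ for every $k$.

Let $\Omega^k$ denote a product of $k$ rotation fields about $y_0$. Then $\|\Omega^kw_1\|\lesssim h^{-1}(tL)^k$. Rotations commute with the flat operator. By Bernstein's inequality, their $j$-fold commutators with $P_a[f']$ are of order two, with coefficients $O(\vt^3(tL)^{j-1})$ supported in $B(0,4L)$. Since $(L/\vt)\vt^3\le tL$, Lemma \ref{l:out} and induction give
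\[
\|\Omega^kw\|_{H^2(\mathcal B)}\lesssim h^{-2}(tL)^k .
\]
The Sobolev inequality on spheres now yields
\[
\int_0^{11L}\sup_\omega|w(y_0+r\omega)|^2r^{n-1}\dd r\lesssim h^{-4}(tL)^{n-1}.
\]
The ball $B(z,2)$ subtends a solid angle $O(|z-y_0|^{1-n})$, and the claim follows.
\end{proof}

Let $e$ be a column of $E_a$. With $P=P(f_0)$ and $\mathcal V=\tilde\zeta\,\dd W(f_\circ)f_>$, define
\[
\mathsf u=[P,\zeta]\big(R[f_0-f_>]e-R[f_\circ]\mathcal VR[f_\circ]e\big).
\]

\begin{lemma}\label{l:spread}
We have $\|[P,\zeta]Re-\mathsf u\|\lesssim h^{2\alpha-20}$. For fixed $f_\flat$ and $\theta$, w.o.p.\ in $f_\sharp$,
\[
\max_j\|1_{Q_j}\mathsf u\|\lesssim h^{-10}\vt^{(n-2)/2}.
\]
\end{lemma}

\begin{proof}
The first claim follows from the resolvent identity, \eqref{good} and Lemma \ref{l:out}. For the second, let $y_0\in Q_j$ with $L\le|y_0|\le2L$. By Lemma \ref{l:cone} with $t=\vt$, transposition and ellipticity, the first term of $\mathsf u$ has norm $O(h^{-3}\vt^{(n-1)/2})$ on $Q_j$.

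The second term is a Gaussian vector. Indeed, it is linear in $f_>$, and
\[
\operatorname{Var}\langle f_>,w\rangle\lesssim h^{2\sigma-n}\vt^{-2\sigma}\|w\|^2_{H^{-\sigma}}\le\vt^{-n}\|w\|_{H^{-\sigma}}^2 .
\]
Take a partition of unity subordinate to unit balls $B_z$. On each ball, the embedding of $H^{\lfloor n/2\rfloor+3}$ in $H^2$ is Hilbert--Schmidt. So the mean square of the second term on $Q_j$ is at most a constant times
\[
\vt^{-n}\sum_z\big\|1_{Q_j}[P,\zeta]R[f_\circ]1_{B_z}\big\|^2\,\|R[f_\circ]e\|^2_{L^\infty(B_z)} .
\]
Group the balls dyadically according to $\max(|z-y_0|,\vt^2L)\asymp tL$. By Lemma \ref{l:cone} with aperture $\vt^2$, the first factor is $O(h^{-4}(\vt^2/t)^{n-1})$. By the same lemma with aperture $\min(t,1)$ and ellipticity, the second factors in the group sum to $O(h^{-6}t^{n-1})$. The mean square is therefore $O(\ell h^{-10}\vt^{n-2})$. Gaussian concentration completes the proof.
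\end{proof}

\subsection{Proof of Theorem \ref{t:init}}
Let $e'$ be a column of $E_b$. We have $(P-Z)\zeta Re=e+[P,\zeta]Re+(i\eta_0-Z)\zeta Re$. So Lemmas \ref{l:ward} and \ref{l:spread} give
\begin{equation}\label{param}
\langle e',Ge-\zeta Re\rangle=-\Phi+O\big(h^{\alpha/2-3}(1+|\Gamma_{bb}|)^{1/2}\big),
\end{equation}
where $\Phi=\sum_j\Phi_j$ and $\Phi_j=\langle Ge',1_{Q_j}\mathsf u\rangle$. In the first two steps, $f_\flat$ and $f_\sharp$ are fixed.

\subsubsection*{First step: the mean of $\Phi_j$ in $\theta_j$ is $O(h^\infty)$}
Let $\theta_j=x+it$, with $|x|\le\ell$ and $0\le t\le1$. For each of the three conformal factors in use, $\Im W\le-ct\chi_j$. Hence the reference resolvents at all sites are holomorphic in $\theta_j$, with norm at most $1/\eta_0$ and nonnegative imaginary part.

On the support of each $\xi_v$, the function $\chi_j$ is comparable to a constant, and $\Im W_v'$ and $\Im W_v''$ are $O(h^{-1}t\chi_j)$. Therefore
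\[
s_0\Im\cZ\ge-Cs_0h^{-2}\eta_0^{-1}t\chi_j .
\]
This loss is absorbed by $\Im W$. So $G$ is holomorphic and $\|G\|\le h^{-3n}$.

At $t=1$ the absorption is at least $ch^{1/2}$ on the ball of radius $10\vt^2L$ about $p_j$. Test the equation against $\bar w$ times a squared cut-off and take imaginary parts. Caccioppoli's inequality then gives, for concentric sub-balls whose radii differ by a fixed fraction of $\vt^2L$,
\[
\|w\|_{\rm inner}\lesssim h^{1/5}\|w\|_{\rm outer}+h^{-1}\|(P_a[f']-i\eta_0)w\|_{\rm outer}.
\]
If $Q_j$ meets the support of $\mathsf u$, these balls do not meet the support of $e$. Iterate the inequality, first for $R[f']e$ and then for $R[f_\circ]\mathcal VR[f_\circ]e$. We obtain $1_{Q_j}\mathsf u=O(h^\infty)$, hence $\Phi_j=O(h^\infty)$ at $t=1$.

Now move the contour in the Gaussian integral to $t=1$. The vertical sides contribute $O(h^\infty)$ because of the factor $e^{-\ell^2/2}$.

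\subsubsection*{Second step: the total effect of resampling}
Let $\theta'$ be an independent copy of $\theta$, and let $\theta^j$ be $\theta$ with its $j$-th entry replaced by $\theta'_j$. For an operator-valued function $T$, put $\Delta_jT=T(\theta^j)-T(\theta)$ and
\[
[T]=\sup_\theta\|T\|+\sup_{\theta,\theta',\,|c_j|\le1}\Big\|\sum_jc_j\Delta_jT\Big\| .
\]
Averaging over signs gives $\sum_j\|\Delta_jTw\|^2\le[T]^2\|w\|^2$, and likewise for $T^*$. It follows that $[T_1T_2]\lesssim[T_1][T_2]$. Inverses are controlled in the same way by
\[
\Delta_j(T^{-1})=-T^{-1}(\Delta_jT)T^{-1}+T^{-1}(\Delta_jT)\,T(\theta^j)^{-1}(\Delta_jT)T^{-1}.
\]
For an orthogonal direct sum, $[T]$ is at most twice the supremum over the summands.

Since $\ell\sum\chi_j\lesssim1$, the multiplication operators $W,W_v',W_v'',\mathcal V$ satisfy $[\,\cdot\,]\lesssim h^{-1}$. Use $\|R_v[f']\|\le1/\eta_0$ and $\|G\|\lesssim1/s_0$, and apply the rules above successively to the reference resolvents, $Z$, $G$ and $\mathsf u$. We get, with an absolute constant $C$,
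\begin{equation}\label{infl}
|\Phi|+\sum_j|\Delta_j\Phi|\lesssim h^{-C\alpha}.
\end{equation}
The number of cells does not enter this bound.

\subsubsection*{Third step: moments}
Let $p\ge1$ be an integer and $\Xi=\Phi^{p-1}\bar\Phi^p$. Since $\Xi(\theta^j)$ does not depend on $\theta_j$, the first step gives
\[
\E|\Phi|^{2p}=\sum_j\E\,\Phi_j(\theta)\big(\Xi(\theta)-\Xi(\theta^j)\big)+O(h^\infty).
\]
The difference is $O\big(|\Delta_j\Phi|(|\Phi(\theta)|^{2p-2}+|\Phi(\theta^j)|^{2p-2})\big)$. Exchange $\theta_j$ and $\theta_j'$ in the second term and use \eqref{infl}:
\[
\E|\Phi|^{2p}\lesssim h^{-C\alpha}\,\E\Big[|\Phi|^{2p-2}\max_j\big(|\Phi_j(\theta)|+|\Phi_j(\theta^j)|\big)\Big]+O(h^\infty).
\]
Now average over $f_\sharp$ on the event \eqref{good}. H\"older's inequality and Lemma \ref{l:spread} give
\[
\|\Phi\|_{L^{2p}}^2\lesssim h^{-C'\alpha+(n-2)/(40\alpha)}\le h^{400},
\]
provided $C_0$ is large. So $\Phi=O(h^{150})$ w.o.p., for all $e,e'$. Apply \eqref{param} first with $a=b$, to bound $\Gamma_{bb}$, and then in general. This proves the first assertion for $Z$ and for $Z'$.

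The corresponding matrices satisfy
\[
\Gamma'-\Gamma=ihs_0\Gamma S\Gamma+(ihs_0)^2\Gamma S\Gamma'S\Gamma .
\]
The diagonal blocks of the left side are $O(h^{100})$, and those of the last term are $o(h)$. Hence $s_0(\Gamma S\Gamma)_{aa}=o(1)$. After normalization this says $(\cK\one)_a=o(1)$. \qed

\section{Propagation of the local law (Theorem \ref{t:law})}\label{s:flow}

All estimates in this section are made while $d\le1$. Theorem \ref{t:init} and Lemma \ref{l:ward} give
\begin{equation}\label{ward}
V_a^*V_b=\Im\Gamma_{ab}+O(h^{100}),\qquad V_a^*V_a=1+O(d),\qquad s\Gamma^*\Gamma\lesssim\Im\Gamma+h^{100}.
\end{equation}
In particular $s\sum_b|\Gamma_{ab}|^2\lesssim1$, and $q(0)\lesssim h^{100}$ by \eqref{direct}. By the symmetry of $\Gamma$,
\begin{equation}\label{contr}
\sum_a\|XV_aB_a\|_{HS}^2=\sum_u\tr\big(X_uB_u\overline{V_u^*V_u}B_uX_u^*\big)=(1+O(d))\sum_u\|X_uB_u\|^2_{HS}.
\end{equation}
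Thus $\cT$ and $\cK$ have norm at most $1+O(d)$ on $\mathfrak h$. The same bound holds for $\|\cdot\|_\infty$.

We use two tools. For a matrix martingale $\sum_v\int N^v\dd w_v$, call $\|\sum N^vN^{v*}\|+\|\sum N^{v*}N^v\|$ its \emph{variance rate}. Suppose the dimensions are polynomial in $1/h$ and the integrated rate is at most $\mathsf v$. By \cite[Theorem 2]{BGM} and stopping,
\begin{equation}\label{freed}
\mathbb P\Big(\sup\Big\|\sum_v\int N^v\dd w_v\Big\|>C\sqrt{\mathsf v(x+\ell)}\Big)\le e^{-x}.
\end{equation}
We apply this on intervals ending at integer times, with $x=\ell^2$ unless stated otherwise.

Next, suppose $\dd U=(\mathcal S-1)U\dd\tau+\dd Y$, with $\mathcal S\in\{\cT,\cK\}$, $Y(\tau')=0$ and $\int d\,\dd\tau\lesssim1$. Gronwall's lemma for $U-Y$ gives
\begin{equation}\label{lin}
\|U(\tau)\|\lesssim\|U(\tau')\|+\|Y(\tau)\|+\int_{\tau'}^\tau\|Y\| .
\end{equation}

\subsection{The equations}

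\begin{lemma}\label{l:ito}
There are independent Brownian motions $w_v$ in the time $\tau$ such that
\[
\dd\Gamma=-\sqrt s\sum_v(\Gamma_{\cdot v}B_v\Gamma_{v\cdot}+\mathfrak E^v)\,\dd w_v+(s\Gamma BDB\Gamma+\mathfrak F)\,\dd\tau .
\]
Here $|\mathfrak E^v_{ab}|\lesssim e_{av}e_{bv}$, and every row and column of $(e_{av})$ satisfies $s\sum(e^2+e^4)\lesssim h^{198}$. Moreover $|\mathfrak F_{ab}|\lesssim h^{100}$ and $s\sum_b|\mathfrak F_{ab}|^2\lesssim h^{200}$.
\end{lemma}

\begin{proof}
By It\^o's formula and the definition of $\cZ$,
\[
\dd G=-\sqrt s\sum_vGW_v'G\,\dd w_v+s\sum_vGW_v'(G-R_v)W_v'G\,\dd\tau,
\]
up to the changes $O(h^{\alpha-1})$ in the derivatives of $W$.

Put $e_{av}=h^{99}|GE_a|_v$. The row bound for $e^2$ is Lemma \ref{l:loc}(iii) with $p=2$. The column bound is the case $p=\infty$ for the Hilbert-valued function $(GE_a)_a$. The scalar case $p=\infty$ gives $\|GE_a\|_{C_v}\lesssim h^{-2}$. So $e_{av}\le1$, except for boundedly many entries in each row or column, which are $O(h^{-102})$. This gives the bounds for $e^4$, and Lemma \ref{l:loc}(i) gives the martingale term.

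For $w$ supported in $C_v$ we have $|E_a^TGw|\lesssim h^{-2}\|w\|$ for all $a$. Lemma \ref{l:loc}(iii) then gives $\|Gw\|_{2C_v}\lesssim h^{-2}\|w\|$. The source $w$ cancels in $P_\circ(G-R_v)w$, so Lemma \ref{l:loc}(ii) applies to $T=G-R_v$. Also $E_v^TTE_v=D_v+O(h^{100})$. Therefore
\[
|(\mathfrak F\sx)_a|\lesssim h^{100}s\sum_v|GE_a|_v\,|GE\sx|_v .
\]
Both bounds on $\mathfrak F$ follow by Cauchy--Schwarz and Lemma \ref{l:ward}.
\end{proof}

Let $p_a=(s\Gamma_{au}^*\Gamma_{au})_u$ and $\pi_a=(s|\Gamma_{au}|^2I)_u$, as elements of $\mathfrak h$. Both have $\|\cdot\|_1\lesssim1$, and $\max_a\|p_a\|\asymp\max_a\|\pi_a\|\asymp\sqrt s\,q$.

\begin{lemma}\label{l:eqs}
Suppose also that $q\le1$.
\begin{enumerate}
\item[(i)] For $\mathcal S\in\{\cT,\cK\}$, the process $\dd\mathcal S-(\mathcal S-1)\mathcal S\,\dd\tau$ has drift $O(d)$ in operator norm and variance rate $O(q+h^{100})$.
\item[(ii)] The process $\dd p_a-(\cT-1)p_a\dd\tau$ has drift $O(\sqrt s(d\sqrt q+h^{99}))$ and variance rate $O(\sqrt s\,q\|\cT\pi_a\|+sh^{198})$.
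\item[(iii)] The process $\dd\Gamma_{ab}-V_a^TDV_b\,\dd\tau$ has drift $O(h^{100})$ and variance rate $O(q^2+h^{198})$. For $a=b$, the subtracted term is $(\cK D)_a\dd\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (iii) is immediate from Lemma \ref{l:ito}. In (i) and (ii), the factor $s$ produces the term with $-1$, and the main covariation of the two factors $\Gamma$ produces $\mathcal S^2$ or $\cT p_a$. The drift $\Gamma^{\rm dr}$ of $\Gamma$ satisfies $|\Gamma^{\rm dr}_{ab}|\lesssim d$ and $s\sum_b|\Gamma^{\rm dr}_{ab}|^2\lesssim d^2$. Schur's test gives the drift bound in (i), and H\"older's inequality with exponents $4,4$ gives the one in (ii). Covariations involving $\mathfrak E^v$ are covered too, because the kernel $s(|\Gamma_{uv}|+e_{uv})e_{uv}$ has row and column sums $O(h^{99})$.

In coordinates, the main coefficient of $\dd w_v$ in (i) is a sum of boundedly many terms $N^v=s^{3/2}\Theta_v\tilde\Gamma\Theta_v'$. Here $\tilde\Gamma$ is a submatrix of $\Gamma$ or $\bar\Gamma$, and $\Theta_v,\Theta_v'$ are diagonal with entries $O(|\Gamma_{va}|)$. By \eqref{ward},
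\[
s\|\Theta_v\tilde\Gamma\|^2\lesssim\Big(\sum_{a,b}|\Gamma_{va}|^2|\Gamma_{ab}|^2|\Gamma_{vb}|^2\Big)^{1/2}+\max_a|\Gamma_{va}|^2\lesssim q/s .
\]
Also $\sum_v\|\Theta_v'\sx\|^2\lesssim\|\sx\|^2/s$. Hence $\sum_v\|N^v\sx\|^2\lesssim q\|\sx\|^2$, and the adjoint has the same form. The error coefficient has entries $O(s^{3/2}|\Gamma_{ua}|e_{uv}e_{av})$. Cauchy--Schwarz bounds its variance rate by $O(h^{100})$.

In (ii), the main variance rate is at most a constant times
\[
s^3\sum_{u,v}|\Gamma_{au}|^2|\Gamma_{uv}|^2|\Gamma_{av}|^2\lesssim\sum_u|(\pi_a)_u|\tr(\cT\pi_a)_u\lesssim\|\pi_a\|\,\|\cT\pi_a\| .
\]
The error contributes $s^3\sum_{u,v}|\Gamma_{au}|^2e_{av}^2e_{uv}^2\lesssim sh^{198}$.
\end{proof}

\subsection{The initial spectral gap}

\begin{lemma}\label{l:gap}
At $\tau=0$, both $\cT\Pi$ and $\Pi\cT$ equal $\Pi+O(h^{100})$. Moreover $\|\cT-\Pi\|\le1-ch^2$ and $\|\cK\|\le1-ch^2$.
\end{lemma}

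\begin{proof}
The first claim follows from \eqref{ward} and the cyclicity of the trace, as in \eqref{contr}. The same computation gives $\|\Pi\cK\|\lesssim\|\cK\one\|_\infty=o(1)$.

Let $\|X\|=1$ and $Y=\cT X$. By \eqref{contr} for $X$ and $X^*$, and by Pythagoras' theorem,
\[
\sum_a\big(\|XV_a-V_aY_a\|_{HS}^2+\|V_a^*X-Y_aV_a^*\|_{HS}^2\big)\lesssim\mathfrak d:=1-\|Y\|^2+Ch^{100}.
\]
Write $a\sim b$ if $a,b$ are distinct and at distance at most $C_n\rho$, where $C_n$ is a large constant depending on $n$. Put $J_{ab}=\Im\Gamma_{ab}$. Computing $V_a^*XV_b$ in two ways gives
\begin{equation}\label{inter}
\sum_{a\sim b}|Y_aJ_{ab}-J_{ab}Y_b|^2\lesssim\mathfrak d .
\end{equation}
The same holds for $Y=\cK X$. In that case use $XV_a-\bar V_aY_a$ and $V_a^TX-Y_aV_a^*$, and the fact that $J_{ab}$ is real.

By Lemma \ref{l:out}, in a common frame $J_{ab}=J^0_{ab}+o(1)$. Here $J^0_{ab}$ is the matrix of multiplication by $e^{it\omega\cdot\mathsf e}$, compressed to the span of $1,i\sqrt n\omega_1,\dots,i\sqrt n\omega_n$. The unit vector $\mathsf e$ is along the edge, and $t\asymp\rho$. An expansion in $t$ shows that $J^0_{ab}J^0_{ba}$ has eigenvalues
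\[
1+O(t^3),\qquad1-\frac{2(n-1)}{n(n+2)}t^2+O(t^3),\qquad1-\frac{t^2}{n+2}+O(t^3).
\]
They are distinct for small $\rho$, since $n>2$. By symmetry, the last eigenspace consists exactly of the gradient components orthogonal to $\mathsf e$.

Suppose that $Y_aJ^0_{ab}=J_{ab}^0Y_b$ and $Y_bJ^0_{ba}=J^0_{ba}Y_a$ for all neighbours $b$ of $a$. Then $Y_a$ commutes with the projections on these last eigenspaces. For large $C_n$, the directions $\mathsf e$ include a basis close to a fixed basis with no two vectors orthogonal. It follows that $Y_a$ is scalar on the value component and scalar on the gradient components. The value--value and value--$\mathsf e$ entries of $J^0_{ab}$ are nonzero, and $J^0_{ab}$ is invertible. If the same relations hold at the neighbours, then $Y_a=Y_b$ is a multiple of the identity.

These finite-dimensional implications are uniform, because the local configurations of sites range over a compact set. With $y_a=\tr Y_a/(n+1)$, we obtain
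\[
\sum_a|Y_a-y_aI|^2+\sum_{a\sim b}|y_a-y_b|^2\lesssim\sum_{a\sim b}|Y_aJ^0_{ab}-J^0_{ab}Y_b|^2 .
\]
Each term on the right is unchanged if $y_aI$ is subtracted from $Y_a$ and $Y_b$. So replacing $J^0$ by $J$ costs $o(1)$ times the left side. Interpolate the $y_a$ by a partition of unity and apply the Poincar\'e inequality on $M$. Together with \eqref{inter}, this gives
\[
\|(1-\Pi)Y\|^2\lesssim h^{-2}\mathfrak d .
\]
We have $\|\Pi Y\|=o(1)$ when $Y=\cK X$, and also when $Y=\cT X$ with $X\perp\one$. Both gaps follow.
\end{proof}

\subsection{Proof of Theorem \ref{t:law}}
Suppose that $\|\cT p_a\|+\|\cT\pi_a\|\lesssim\sqrt s\,\mathfrak m$ for all $a$ on an interval $[\tau',\tau]$. Apply Duhamel's formula in Lemma \ref{l:eqs}(ii), with kernel $e^{-(\tau-\cdot)}$. Since $\sqrt s$ decays only like $e^{-\tau/2}$, \eqref{freed} gives
\begin{equation}\label{qest}
q(\tau)\lesssim q(\tau')+\ell^C\big(\mathfrak m+\sqrt{q\mathfrak m}+d\sqrt q+h^{99}\big).
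\end{equation}
In the bracket, $q,d,\mathfrak m$ stand for deterministic upper bounds on the interval.

\subsubsection*{First step: $0\le\tau\le\tau_1=3\ell$}
Stop when $q=h^{40}$ or $d=h^{35}$. For $\mathcal S\in\{\cT,\cK\}$, with initial value $\mathcal S_0$, put
\[
U=\mathcal S\big(1-(1-e^{-\tau})\mathcal S_0\big)-e^{-\tau}\mathcal S_0 .
\]
Then $U(0)=0$, and the main drift of $U$ is $(\mathcal S-1)U$. By Lemma \ref{l:eqs}(i) and \eqref{lin}, $\|U\|\lesssim\ell^Ch^{20}$. Consequently
\[
\|\cT X\|\lesssim\|\cT_0X\|+\ell^Ch^{20}\|X\|\lesssim\sqrt{s_0}\,q(0)\|X\|_1+\ell^Ch^{20}\|X\| .
\]
So \eqref{qest} applies with $\mathfrak m=\ell^Ch^{60}$ and gives $q\lesssim\ell^Ch^{50}$. Lemma \ref{l:eqs}(iii) and Gronwall's lemma, with $\|\cK\|_{\infty\to\infty}\le1+O(d)$, give $d\lesssim\ell^Ce^{\tau_1}h^{40}=\ell^Ch^{37}$. Thus w.o.p.\ the process is not stopped.

At time $\tau_1$ we have $\mathcal S(1-(1-h^3)\mathcal S_0)=O(h^3)$. For $\mathcal S=\cK$, the second factor has an inverse of norm $O(h^{-2})$ by Lemma \ref{l:gap}. For $\mathcal S=\cT$, multiply on the right by $(1-(1-h^3)(\cT_0-\Pi))^{-1}(1-\Pi)$ and use the same lemma. This gives $\nu(\tau_1)\lesssim h$.

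\subsubsection*{Second step: $\tau\ge\tau_1$ and $K\ge\ell^{A_2}$}
Stop when $q=\ell^{A_1}\delta$ or $d=\ell^{2A_1}\delta$. Below, $C$ depends only on $n$, and $A_2$ is large in terms of $A_1$. Apply \eqref{lin} to $\cT(1-\Pi)$ and $\cK$. It gives
\[
\nu\lesssim h+\ell^{C+2A_1}\delta^{1/2}\lesssim\delta^{1/40}.
\]
Since $\|\Pi X\|\lesssim\Lambda^{-1/2}\|X\|_1$, we may take $\mathfrak m=\delta$ in \eqref{qest}. Hence $q\lesssim\ell^{C+A_1/2}\delta$.

For $d$, iterate the integral equation for $D$ from Lemma \ref{l:eqs}(iii) $k=80n+1$ times. The remainder contains products $\cK(\sigma_1)\cdots\cK(\sigma_k)$ with $\sigma_1\ge\dots\ge\sigma_k$. We have $\|\cK\|_{\mathfrak h\to\infty}\lesssim\sqrt s$ and $\|X\|\lesssim\sqrt\Lambda\|X\|_\infty$. So the norm of such a product for $\|\cdot\|_\infty$ is at most a constant times
\[
K(\sigma_1)^{1/2}\delta(\sigma_1)^{(k-1)/40}\lesssim\delta(\sigma_1)^n\le\ell^{-k-1}.
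\]
The time interval has length $O(\ell)$, so the remainder can be absorbed. This bounds $\|D\|_\infty$, and then $d$, by $O(\ell^{C+A_1}\delta)$. For $A_1>2C+2$ both stopping bounds are strictly improved. \qed

\section{Wick's rule (Theorem \ref{t:wick})}\label{s:wick}

The error in the local law grows as $K$ decreases. The Wick forms, in contrast, obey linear equations, and we show that they become and remain polynomially small.

Put $\|\sx\|_{(p)}=\Lambda^{1/2-1/p}\|\sx\|_p$. By admissibility and H\"older's inequality,
\begin{equation}\label{holder}
|F(\sx_1,\dots,\sx_k)|\lesssim\prod_l\|\sx_l\|_{(p_l)}\qquad\text{if }p_l\ge2,\ \sum1/p_l\le1 .
\end{equation}
This remains true if the coefficients of $F$ are replaced by their absolute values.

Define $\tau_*$ and $\tau_3$ by $K(\tau_*)=h^{-\eps}$ and $K(\tau_3)=\ell^{A_3}$. We first work on $[\tau_*,\tau_3]$, and kill all processes if the bounds of Theorem \ref{t:law} fail. Until the last step, the exponents in $\ell^C$ depend only on $n$ and $m$. Theorem \ref{t:law} and \eqref{direct} give
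\begin{equation}\label{env}
|V_{va}|\lesssim\ell^C\Lambda^{-1/2}+\sqrt s|H_{va}|,\qquad s\sum_v|H_{va}|^2\lesssim h^{n-4},
\end{equation}
and therefore $\|\Psi_i\|_{(m)}\lesssim\ell^C$ and $\|\Psi_i\|_{(\infty)}\lesssim h^{-3\eps}$.

\subsubsection*{First step: a closed family of quantities}
Given $\Gamma$, let $\omega$ be a real centred Gaussian vector with covariance $\mathbf J=\Im\Gamma/\Lambda'$. For $i+2j\le k$ consider
\[
U_{i,j}=\Lambda^{-j}\sum_{b_1,\dots,b_j}\E_\omega\big|F(\Psi^\pm_{a_1},\dots,\Psi^\pm_{a_i},\ \Psi^\pm_{b_1},\Psi^\pm_{b_1},\dots,\Psi^\pm_{b_j},\Psi^\pm_{b_j},\ \omega,\dots,\omega)\big|^2 ,
\]
where the squared modulus is summed over components. There are $i$ \emph{fixed} slots and $j$ \emph{pairs}. We call $i+j$ the \emph{level}. Fix $p\ge2$. Let $\mathcal N_r(\tau)$ be the maximum of $\|U_{i,j}\|_{L^p}$ over levels at most $r$, fixed sites and conjugations. Put $\mathcal N=\mathcal N_m$.

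Two facts lower the level. First, by \eqref{ward},
\[
\Lambda^{-1}\sum_v\bar\Psi_v\Psi_v^T\lesssim\mathbf J+h^{100}/\Lambda .
\]
So a single slot $\Psi_v^\pm$, averaged over $v$ in mean square, is dominated by an independent copy $\omega'$ of $\omega$, up to a negligible error.

Second, let $T$ be a homogeneous polynomial. Then $T(\omega+t\omega')$ has the law of a multiple of $T(\omega)$. So all its coefficients in $t$ have $L^2$ norm $O(\|T(\omega)\|_{L^2})$. Hence an averaged single slot, or two slots contracted with $\mathbf J$, may be replaced by slots $\omega$ at the cost of a constant.

\subsubsection*{Second step: initial values}
By \eqref{holder}, $\mathcal N(\tau_*)\lesssim\ell^C$. The covariance of $\sqrt{\Lambda'}\omega$ is $c_{ii'}+O(d)$. The variable $\sQ(\omega,\omega)$ has mean $1+O(d)$ and variance $O(1/K)$. Hence $F(\omega)$ differs by $O(\ell^CK^{-1/2})$ in $L^2$ from the $\mu$-integral of the Wick product of the $\sqrt{\Lambda'}\omega_{i_l}$. That integral has mean square at most a constant times
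\[
\Lambda^{-2}\sum_{a,b}|\Im\Gamma_{ab}|\lesssim K^{-1/2}.
\]
So $\mathcal N_0(\tau_*)\lesssim\ell^Ch^{\eps/2}$.

\subsubsection*{Third step: It\^o's formula}
Lemma \ref{l:ito}, without its error terms, gives
\begin{align*}
\dd\Psi_a&=-\tfrac12\Psi_a\dd\tau-\sum_v\Psi_vV_{va}\,\dd w_v+\sqrt s\sum_v\Psi_vB_vD_vV_{va}\,\dd\tau,\\
\Lambda'\dd\mathbf J&=-s^{-1/2}\sum_v\Im(\Psi_vB_v\Psi_v^T)\,\dd w_v+\sum_v\Im(\Psi_vB_vD_vB_v\Psi_v^T)\,\dd\tau .
\end{align*}
Each $U_{i,j}$ is a polynomial in $\Psi,\bar\Psi,\mathbf J$. Call a drift term, or the square root of a variance rate, \emph{small} if its $L^p$ norm is $O(\ell^CK^{-1/80}\mathcal N+h^{20})$. We now list all the terms of $\dd U_{i,j}$.

(a) \emph{Errors from Lemma \ref{l:ito} and \eqref{ward} are small.} In a term containing $\mathfrak E^v$, at most four vectors are replaced by vectors dominated by $\sqrt s\,e_{\cdot v}$, and $\|\sqrt s\,e_{\cdot v}\|_{(4)}\lesssim h^{49}$. Their coefficients are square summable in $v$. The other errors are entrywise $O(h^{99})$ relative to the natural sizes $\Lambda^{-1/2}$ of $\Psi$ and $\Lambda^{-1}$ of $\mathbf J$. In \eqref{holder} the remaining factors cost at most $h^{-6}$.

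(b) \emph{Terms containing $\dd\mathbf J$ are small.} Differentiating a Gaussian expectation with respect to the covariance, in the direction $\sx\otimes\sx'$, replaces two slots $\omega$ by $\sx$ and $\sx'$. By Cauchy--Schwarz, each resulting expression has $L^p$ norm $O(\mathcal N)$. The squares of the martingale coefficients of $\mathbf J$ sum to $O(1/K)$, and its drift coefficients sum to $O(d)$. For covariations with $\dd\Psi$, use \eqref{env}.

(c) \emph{Each pair contributes the covariation of its two slots.} Regard the pair as an element $X$ of $\mathfrak h$. Up to conjugation or transposition, its covariation is $\cT X$ or $\cK X$. The parts $\cT(1-\Pi)X$ and $\cK X$ are small, since $\nu\lesssim K^{-1/80}$. By \eqref{ward}, $\Pi X$ is the contraction of the two slots with $\mathbf J$, which has lower level.

(d) \emph{The terms $-\frac12\Psi$ give the drift $-(i+2j)U_{i,j}$.}

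(e) \emph{All remaining terms lower the level.} They are the martingale and $D$ terms of one slot, and the covariation of two slots not in the same pair. Insert \eqref{env}. The part containing $H$ is small. In the other part, one slot becomes an averaged single slot, or two slots become a new averaged pair, at the cost of a factor $\ell^C$. For the $D$ term we use $\sqrt s\,d\lesssim\ell^C\Lambda^{-1/2}$. When a pair is broken, its other slot becomes an averaged single slot. So either one fixed slot or pair is lost, or two are lost and one pair is created. By the first step, the level drops.

In summary, at level $r$ and up to small terms,
\[
\dd U=-(i+2j)U\,\dd\tau+O\big(\ell^C(\sqrt{UU'}+U')\big)\dd\tau+\dd Y .
\]
Here $\|U'\|_{L^p}\lesssim\mathcal N_{r-1}$, and $Y$ is a martingale with variance rate $O(\ell^CUU')$. At level $0$ there are only small terms.

\subsubsection*{Fourth step: solving the system}
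Put $x_r=\sup_{[\tau_*,\tau_3]}(h^\eps K)^{-1/80}\mathcal N_r$, which is finite. We use Duhamel's formula, the Burkholder--Davis--Gundy inequality and Minkowski's inequality. For $r\ge1$ the decay rate is at least $1$, and the interval has length $O(\ell)$. We obtain
\begin{align*}
x_0&\lesssim\ell^C\big(1+\ell^{-A_3/80}x_m\big),\\
x_r&\lesssim\ell^C\big(1+\ell^{-A_3/80}x_m+x_{r-1}+\sqrt{x_rx_{r-1}}\big).
\end{align*}
By induction, $x_m\lesssim\ell^C(1+\ell^{-A_3/80}x_m)$, with $C$ independent of $p$ and $A_3$. Choose $A_3>80(C+1)$. Then $x_m\lesssim\ell^C$. In particular, for every $p$,
\[
\mathcal X(\tau):=\max\|F(\Psi^\pm_{i_1},\dots,\Psi^\pm_{i_k})\|_{L^p}\lesssim h^{\eps/200}\qquad(\tau_2\le\tau\le\tau_3).
\]

\subsubsection*{Fifth step: the remaining time}
After $\tau_3$ only a time $O(\log\ell)$ remains. Kill the processes when $d>C_1\bar d$, so that $d\sqrt K\lesssim\sqrt\ell$. Apart from the linear decay and errors as in (a), the drift and the variance rate of $F(\Psi_{i_1}^\pm,\dots,\Psi^\pm_{i_k})$ are bounded by sums $\sum_v\mathsf w_v|F_v|$ and $\sum_v\mathsf w_v|F_v|^2$. The $F_v$ are values of the same kind.

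The weights satisfy $\sum_v\mathsf w_v\lesssim1+d\sqrt K\lesssim\sqrt\ell$. Since $|V_{va}|\lesssim\sqrt s(1+|H_{va}|)$, they are also bounded by $\ell^{C'}$ times an $\mathcal F_0$-measurable probability vector, with $C'$ independent of $p$. By Jensen's inequality, the first sum has $L^p$ norm $O(\ell^{1/2+C'/p}\mathcal X)$. The second has $L^{p/2}$ norm $O(\ell^{1/2+2C'/p}\mathcal X^2)$.

For $p\ge8C'$, It\^o's formula for $|F|^p$ and Gronwall's lemma show that $\mathcal X+h^{20}$ grows by a factor at most $\exp(O(\ell^{3/4}\log\ell))=h^{-o(1)}$. Thus $\mathcal X\lesssim h^{\eps/300}$ from $\tau_2$ on. A further use of the Burkholder--Davis--Gundy inequality puts the supremum over time inside the norm, at the cost of a power of $\ell$. Markov's inequality and a union bound over the indices conclude the proof. \qed

\section{The logarithmic scale and the eigenfunctions (Theorems \ref{t:berry} and \ref{t:sup})}\label{s:end}

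\subsection{Completion of the flow}

\begin{lemma}\label{l:last}
For suitable constants $C_1$ and $A$, with probability $1-O(h^{10n})$ we have $d<C_1\bar d$ from $\tau_2$ until $s=\eta$.
\end{lemma}

\begin{proof}
Theorem \ref{t:law} gives $d(\tau_2)\lesssim\bar d(\tau_2)$ and $\nu(\tau_2)=o(1)$. Stop when $d=C_1\bar d$. The function $\bar d$ grows at an exponential rate at least $1/4$, and it is at most $2A^{-1/2}$. The implicit constants below do not depend on $C_1$ or $A$, provided $C_1A^{-1/2}$ is small.

Apply Theorem \ref{t:wick} with $k=4$, to measures carried by tuples of indices at a common site. Every term of \eqref{wickform} except the first contains a factor $\sQ$. We draw two consequences.

First, let $\sx=\sum c_i\Psi_i$, with $\|\sx\|\lesssim1$ and $\sum|c_i|$ at most a power of $\ell$. Evaluating $F(\sx,\sx,\bar\sx,\bar\sx)$ gives $\|\sx\|_{(4)}\lesssim1$. This applies to $\Psi_a$ and to the columns of $s^{3/2}\Gamma B^2\Gamma$. Hence $q^2\lesssim1/K$, and each block of $\cK\one=(s(\Gamma B^2\Gamma)_{aa})_a$ has variance rate $O(1/K)$. Apply \eqref{freed} with $x$ a large multiple of $\ell$. With the required probability, the martingale parts of all $\Gamma_{ab}$ and $(\cK\one)_a$, started at $\tau_2$, are $O(\sqrt{\ell/K})$. Then Lemma \ref{l:eqs}(i) and \eqref{lin} give
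\[
\|\cK\one\|/\|\one\|\lesssim o(1)+C_1\bar d .
\]

Second, the inner product of two rows of $\cK$, at sites $a$ and $b$, is a sum over sites of a form in $\Psi_a,\Psi_a,\bar\Psi_b,\bar\Psi_b$. It is therefore bounded by a constant times
\[
\Lambda^{-1}\big(h^{\eps/400}+|\Gamma_{ab}|+|(\cK\one)_a|+|(\cK\one)_b|\big).
\]
Taking the Hilbert--Schmidt norm of this Gram matrix gives $\|\cK\|^2\lesssim o(1)+C_1A^{-1/2}$. So $\|\cK\|\le1/8$ when $A$ is large in terms of $C_1$.

Gronwall's lemma in $\mathfrak h$, applied to Lemma \ref{l:eqs}(iii), now gives $\|D\|\lesssim\sqrt\Lambda\,\bar d$. Consequently
\[
|V_a^TDV_b|\lesssim\|\Psi_a\|_{(4)}\|\Psi_b\|_{(4)}\Lambda^{-1/2}\|D\|\lesssim\bar d .
\]
Integrating in time gives $d\lesssim\bar d$. Choose $C_1$ larger than the implicit constant, and then choose $A$.
\end{proof}

\subsection{Proof of Theorem \ref{t:sup}}
At $s=\eta$ the conformal factor is $f$, and $Z=i\eta EB^2E^T+ih^{3n}$. Consider any eigenfunction with $|h^2\lambda_j^2-1|\le h^{3n}$. Let $\psi$ be the positive multiple of $e^{\kappa f}\varphi_j$ with $\|\psi\|=1$, and put $\sx=E^T\psi$. Lemma \ref{l:loc} gives $\|\sx\|\asymp1$. From $\psi=G(P(f)-Z)\psi$ and \eqref{eig},
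\begin{equation}\label{rep}
\sx=-i\eta\,\Gamma B^2\sx+O(h^{2n-1}).
\end{equation}
By Lemma \ref{l:last} and \eqref{ward}, the rows of $\Gamma$ have norm $O(\eta^{-1/2})$. Hence $\|\sx\|_\infty\lesssim\sqrt\eta$. Lemma \ref{l:loc}(iii) and ellipticity give $\|\psi\|_\infty\lesssim\sqrt\eta$, that is,
\[
\|\varphi_j\|_\infty\lesssim h^{-n/2}\sqrt\eta\lesssim\sqrt\ell .
\]

This conclusion concerns $f$ alone, and on $\{\|f\|_{C^4}\le N\}$ it fails with probability $O(h^{10n})$. A dyadic range of frequencies is covered by $O(h^{-3n})$ values of $h$. Apply the Borel--Cantelli lemma, and then let $N\to\infty$. \qed

\subsection{Proof of Theorem \ref{t:berry}}
Equation \eqref{rep} says that $\sx=\sum c_i\Psi_i+O(h^{2n-1})$, with $\sum|c_i|\lesssim\sqrt{\Lambda\eta}\lesssim\sqrt\ell$. By multilinearity, Theorem \ref{t:wick} and Lemma \ref{l:last}, we get $F(\sx)=o(1)$ for any fixed finite family of admissible measures. This holds simultaneously for all eigenfunctions in the window.

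Multiplying an admissible measure by factors $c_{i_li_{l'}}$ and taking marginals preserves admissibility. So we can invert \eqref{wickform} in the usual way. With $\hat\sx=(\Lambda'/\sQ(\sx,\sx))^{1/2}\sx$, this gives
\begin{equation}\label{mom}
\int\prod_{l=1}^k\hat\sx_{i_l}\,\dd\mu=\int\sum_{\text{perfect pairings }\mathfrak p}\ \prod_{\{l,l'\}\in\mathfrak p}c_{i_li_{l'}}\,\dd\mu+o(1).
\end{equation}

First fix one value of $\rho$, and take $\mu$ uniform on the diagonal tuples with $k$ even. Then \eqref{mom}, Lemma \ref{l:loc}(iii), ellipticity and the Borel--Cantelli lemma show that almost surely $\sup_j\|\varphi_j\|_{L^k(g)}<\infty$ for every $k$. By interior estimates, the local $C^3$ norms of $\varphi_{j,x}$ have bounded moments in $x$. This gives tightness in $C^2_{\rm loc}$.

Now let $\rho$ be arbitrarily small. Let $i_l(x)$ be the value component at the site nearest to $\exp_x^{g_0}(he^{-f_\flat(x)}y_l)$. Let $\mu$ be the image of $we^{nf_\flat}\dd v_{g_0}$ under $x\mapsto(i_l(x))_l$. It is admissible. Lemma \ref{l:out} and Theorem \ref{t:init} give
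\[
c_{i_li_{l'}}=\E\,\sB(y_l)\sB(y_{l'})+O(\rho)+o(1).
\]
The normalization of $E_a$ divides the value component by $\gamma_n^{1/2}\sk_a^\kappa$, up to $o(1)$. This cancels the factor $e^{\kappa f}$ in $\psi$. So the value component of $\hat\sx$ at $a$ is $\varsigma_j\varphi_j(a)$, up to an error whose moments over sites are $o(1)$. The number $\varsigma_j\asymp1$ does not depend on $a$.

Replacing the nearest sites by the points in the theorem changes the moments of $\varphi_j$ by $O(\rho)+o(1)$. The constant is independent of $\rho$, by the bounds of the previous paragraph. The case $k=2$, $y_1=y_2=0$, summed over a partition of unity, gives $\varsigma_j=1+O(\rho)+o(1)$. Hence \eqref{mom} gives the asserted moments up to $O(\rho)+o(1)$.

Apply the Borel--Cantelli lemma for integers $N,m$, a sequence $\rho\to0$, and countable dense sets of $w$ and $y_l$. The uniform moment bounds extend the limit to all $w$ and $y_l$. Gaussian laws are determined by their moments, so tightness gives convergence in law. \qed

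\subsection{Proof of Corollary \ref{c:nodal}}
Let $\mathcal D_{j,x}$ be the nodal domain of $\varphi_j$ containing $x$. The number of nodal domains, divided by $\lambda_j^n$, equals
\begin{equation}\label{count}
\int_M\frac{\dd v_g(x)}{\lambda_j^n\vol_g(\mathcal D_{j,x})}.
\end{equation}
By the Faber--Krahn inequality the integrand is uniformly bounded, and so is $|\mathcal D|^{-1}$.

We first show that almost surely $\mathcal D$ is bounded or has infinite volume. Consider a cube of side $t$. By stationarity, $t^n\E[1_{\{\mathcal D\text{ unbounded}\}}|\mathcal D|^{-1}]$ is at most the expected number of nodal domains of $\sB$ meeting the boundary of the cube. Each such domain contains a vertex, or a critical point of the restriction of $\sB$ to an open face of some dimension at most $n-1$. By the Kac--Rice formula, the expected number of these points is $O(t^{n-1})$. Letting $t\to\infty$ proves the claim.

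By Bulinskaya's lemma, almost surely $\nabla\sB\ne0$ on $\{\sB=0\}$, and $\sB(0)\ne0$. Use a Skorokhod representation of the convergence in Theorem \ref{t:berry}. If $\mathcal D$ is bounded, it is stable under $C^1$ perturbations, so $\lambda_j^n\vol_g(\mathcal D_{j,x})\to|\mathcal D|$. If $|\mathcal D|=\infty$, every compact connected subset of $\mathcal D$ containing $0$ eventually lies in the rescaled domain, so the rescaled volumes tend to infinity.

By dominated convergence, \eqref{count} tends to $\vol_g(M)\,\E|\mathcal D|^{-1}$. This constant is positive. Indeed, the support of the law of $\sB$ contains the radial solution of the Helmholtz equation, whose central nodal domain is a ball with regular boundary. \qed

\end{document}
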